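\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec}
\usepackage[textwidth=16.5cm,textheight=21cm]{geometry}
\usepackage{hyperref}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}[.]

\newtheorem{KeyTheorem}{Theorem}
\newtheorem{KeyCorollary}[KeyTheorem]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainLemma}[MainTheorem]{Lemma}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{petal}[lem]{Petal Lemma}
\newtheorem{seed}[lem]{Seed Lemma}
\newtheorem{symm}[lem]{Symmetrization Lemma}
\newtheorem{nondeg}[lem]{Non-degeneracy Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FN}{\mathcal F_N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bk}{\mathbf k}
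\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Zero-dimensional invariant measures and\\ the optimality of the Herman condition\\ for the Arnold family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Herman condition in Yoccoz's global linearization theorem is optimal within the Arnold family $x\mapsto x+b+\frac a{2\pi}\sin 2\pi x$, $0<a<1$, and within every similar family given by a trigonometric polynomial. Linearization fails in a strong sense. If the rotation number is not Herman and $a$ is close to $1$, or if it is not Brjuno and $a$ is arbitrary, then the invariant measure has Hausdorff dimension zero. It follows that the Herman and Brjuno conditions are also the optimal ones for smooth, absolutely continuous, and H\"older linearization of analytic circle diffeomorphisms.
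\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An analytic circle diffeomorphism without periodic points is a rotation in a continuous coordinate, and the arithmetic of its rotation number decides how regular this coordinate has to be. Yoccoz~\cite{Yoc02} found the exact condition, named after Herman, under which it is always analytic. His examples for the remaining rotation numbers come from an infinite gluing construction. This leaves two questions. Is the condition still necessary for explicit maps, first of all for the Arnold family? Is it still necessary if much less is asked of the conjugacy, for instance absolute continuity? Theorem~\ref{thm:arnold} answers both in the affirmative.

The mechanism comes from the work of Dudko, Luo and Zhang~\cite{DLZ26}, who proved, using~\cite{BCR26}, that Siegel disks of polynomials have Brjuno rotation numbers. They show that the number of critical points bounds the multiplicity of all parabolic limits of renormalizations. Each near-parabolic level therefore costs a definite multiple of $\log q_{n+1}/q_n$ in the logarithm of the conformal radius, and the costs add up along the renormalization tower.

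We run this scheme on annuli around the circle. The compactness of renormalizations, which in~\cite{DLZ26} comes from pseudo-Siegel bounds, is replaced here by elementary estimates that lose a power of $q_n$ on level $n$. Neither the Brjuno nor the Herman condition is sensitive to such a loss.

We state the main consequences and their background in~\S\ref{ss:history}. After the definitions in~\S\ref{ss:notation}, the underlying results are stated in~\S\ref{ss:flat} and~\S\ref{ss:tower}. The proofs are outlined in~\S\ref{ss:outline}.

\subsection{Global linearization: the Herman condition and its history}\label{ss:history}
Let $f$ be an analytic circle diffeomorphism with irrational rotation number $\theta$. It has a unique invariant probability measure $\mu$, and by Denjoy's theorem $x\mapsto\mu[0,x]$ conjugates $f$ to the rotation by $\theta$. We write $\dim\mu$ for the smallest Hausdorff dimension of a set of full measure. If the conjugacy is H\"older or absolutely continuous, then $\dim\mu>0$.

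Arnold~\cite{Arn61} proved analytic linearization for Diophantine $\theta$ and $f$ close to a rotation. He also showed that $\mu$ can be singular. Herman~\cite{Her79} removed the closeness assumption for almost every $\theta$. Yoccoz~\cite{Yoc02} obtained the sharp statements; see also the survey~\cite{EFK18}.
\begin{itemize}
\item[\bf(B)] All diffeomorphisms with rotation number $\theta$ that are close enough to the rotation on a given complex strip are analytically linearizable if and only if $\theta$ is Brjuno.
\item[\bf(H)] All analytic diffeomorphisms with rotation number $\theta$ are analytically linearizable if and only if $\theta$ is Herman.
\end{itemize}
Both arithmetic conditions are recalled in~\S\ref{ss:notation}.

Let $\varphi$ be a non-constant real trigonometric polynomial of period $1$, normalized by $\min\varphi'=-1$, and put
\begin{equation}\label{eq:family}
f_{a,b}(x)=x+b+a\varphi(x),\qquad 0<a<1,\quad b\in\R .
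\end{equation}
The Arnold family is the case $\varphi(x)=\frac1{2\pi}\sin2\pi x$. For each $a$, every rotation number occurs for some $b$.

In the Arnold family, Geyer~\cite{Gey01} showed that an analytically linearizable map has a Brjuno rotation number. Fagella and Geyer~\cite{FG03} studied the arc of linearizable parameters that issues from a Brjuno rotation. Using a result of Herman, they showed that it ends before $a=1$ for certain non-Herman numbers. The family also contains maps that are smoothly but not analytically linearizable~\cite{BFGH05}, so the failure of analytic linearization does not by itself make $\mu$ singular. Sadovskaya~\cite{Sad09} constructed $C^\infty$ diffeomorphisms with $\dim\mu=0$ for every Liouville rotation number; by (H), this is impossible in the analytic class. For quadratic Siegel disks of high type, the Herman condition is known to decide whether the critical point is on the boundary~\cite{Che25,SY25}.

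\begin{KeyTheorem}\label{thm:arnold}
Fix an irrational $\theta$, and consider the maps~\eqref{eq:family} with rotation number $\theta$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\theta$ is not Herman, then there is $a_1=a_1(\theta,\varphi)<1$ such that $\dim\mu=0$ for all $a\in(a_1,1)$.
\item If $\theta$ is not Brjuno, then $\dim\mu=0$ for all $a\in(0,1)$.
\end{enumerate}
\end{KeyTheorem}

Together with (B) and (H), this gives the following.

\begin{KeyCorollary}
All Arnold diffeomorphisms with irrational rotation number $\theta$ are analytically linearizable if and only if $\theta$ is Herman. Moreover, {\rm(B)} and {\rm(H)} remain true if the conjugacy is only required to be $C^\infty$, or $C^1$, or absolutely continuous, or quasisymmetric, or H\"older.
\end{KeyCorollary}

\subsection{Notations and definitions}\label{ss:notation}
We may assume that $\theta\in(0,1)$. We use the following arithmetic notation.
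\begin{itemize}
\item $p_n/q_n$ are the convergents of $\theta$, with $q_0=1$, and $Q_n=2q_n$.
\item $\alpha_0=\theta$, $\alpha_{n+1}=\{1/\alpha_n\}$, and $\ell_n=\log(1/\alpha_n)$.
\item $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n=|q_n\theta-p_n|$, so that $1/(2q_{n+1})<\beta_n<1/q_{n+1}$.
\item $\bB_n=\beta_{n-1}^{-1}\sum_{k\ge n}\beta_{k-1}\ell_k$ is the Brjuno function of $\alpha_n$.
\item $r_n(x)=e^x$ for $x\le\ell_n$, and $r_n(x)=e^{\ell_n}(x-\ell_n+1)$ for $x\ge\ell_n$.
\end{itemize}
The number $\theta$ is \emph{Brjuno} if $\sum\log q_{n+1}/q_n<\infty$. A Brjuno number is \emph{Herman} if for every $m$ there is $n>m$ with $r_{n-1}\circ\dots\circ r_m(0)\ge\bB_n$; see~\cite{Yoc02,EFK18}.

Let $\FN$ be the class of entire functions $f$ such that
\begin{itemize}
\item $f(z+1)=f(z)+1$, and $f$ restricts to an increasing diffeomorphism of $\R$ with irrational rotation number;
\item $f$ is a covering over $\C\setminus S$, where $S$ is a union of at most $N$ cosets of $\Z$;
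\item $\|f\|:=\max_\R|\log f'|\ge1/N$.
\end{itemize}

Write $\Sigma_h=\{|\Im w|<h\}$. A \emph{band} is a simply connected domain $U$, with $\R\subset U\ne\C$, that is invariant under $z\mapsto z\pm1$ and $z\mapsto\bar z$. It has a \emph{uniformization} $\Phi\colon\Sigma_h\to U$, a conformal isomorphism commuting with these maps. The number $h=\hgt U$ is the \emph{height} of $U$. It is half the modulus of $U/\Z$, so it is monotone under inclusion. The \emph{depth} of $w\in\Sigma_h$ is $h-|\Im w|$.

A band is an \emph{$\eps$-chart} of $f$ if
\begin{equation}\label{eq:chart}
f\circ\Phi=\Phi\circ F\quad\text{and}\quad|F(w)-w-\theta|\le\eps\qquad\text{on }\Sigma_{h-\eps}
\end{equation}
for some holomorphic $F$. The condition is vacuous if $h\le\eps$.

\subsection{Flat returns and tall charts}\label{ss:flat}
Let $p/q$ be a reduced fraction, $Q=2q$, and $g=f^q-p$. For $0<\delta\le1/2$, we call the return map $g$ \emph{$\delta$-flat} if, for every $x\in\R$,
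\[
|g'-1|<\delta\quad\text{on the closed disk with center $x$ and radius }|g(x)-x|/\delta .
\]
This property weakens as $\delta$ increases. It may concern an extremely thin neighborhood of the circle. Our first main result says that in $\FN$ it nevertheless forces $f$ to be nearly a rotation on a band of large height compared with $1/q$.

\begin{MainTheorem}\label{thm:A}
There are constants $\bk\ge1$ and $c,C>0$, depending only on $N$, with the following property. Let $f\in\FN$ and $\eps=Q^{-5\bk}$. If $g=f^q-p$ is $\delta$-flat with $\delta\le Q^{-C}$, then $|\theta-p/q|\le\eps$, and $f$ has an $\eps$-chart of height
\[
h\ \ge\ \frac cq\log\frac1\delta .
\]
If in addition $K$ is a band such that $|g'-1|\le\delta$ on $f^j(K)$ for $0\le j<q$, then
\[
h\ \ge\ \hgt K+\frac cq\log\frac1\delta .
\]
\end{MainTheorem}

\subsection{The tower of heights}\label{ss:tower}
Put $\eps_n=Q_n^{-5\bk}$, and let $D_n>0$ be the supremum of the heights of the $\eps_n$-charts of $f$. The next lemma plays the role of the antirenormalization estimate of~\cite{DLZ26}.

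\begin{MainLemma}\label{lem:B}
There are $c,C>0$, depending only on $N$, such that every $f\in\FN$ satisfies
\begin{gather}
D_{n+1}\le D_n\le\frac4{\|f\|}+3\eps_n,\label{eq:B0}\\
D_n\ \ge\ D_{n+1}+\frac{c\log(q_{n+1}D_{n+1})-C\log Q_n}{q_n}.\label{eq:B1}
\end{gather}
If $\dim\mu>0$, then there is $C_f$ such that for all large $n$
\begin{equation}\label{eq:B2}
D_n\ \ge\ c\sum_{k\ge n}\frac{\log q_{k+1}}{q_k}-C_f\frac{\log^2Q_n}{q_n}.
\end{equation}
\end{MainLemma}

Estimate~\eqref{eq:B2} holds only beyond a level that depends on $f$. If $\theta$ is not Herman, the uniform estimate~\eqref{eq:B1} carries it back to a level that does not.

\begin{MainTheorem}\label{thm:C}
Let $f\in\FN$ satisfy $\dim\mu>0$. Then $\theta$ is Brjuno. If $\theta$ is not Herman, then $\|f\|$ is bounded by a constant that depends only on $\theta$ and $N$.
\end{MainTheorem}

\begin{proof}[Proof of Theorem~\ref{thm:arnold} modulo Theorem~\ref{thm:C}]
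Let $d$ be the degree of $\varphi$. The map $f_{a,b}$ has at most $2d$ critical values modulo $\Z$. Its set of finite asymptotic values is $\Z$-invariant, and it is finite by the Denjoy--Carleman--Ahlfors theorem, so it is empty. Also, $\|f_{a,b}\|\ge\log\frac1{1-a}$. Thus $f_{a,b}$ belongs to some $\FN$, which gives (ii). For $a\ge1/2$ it belongs to $\mathcal F_{2d}$, and $\|f_{a,b}\|\to\infty$ as $a\to1$. This gives (i).
\end{proof}

\subsection{Outline of the paper}\label{ss:outline}
Section~\ref{s:prep} collects distortion estimates for bands. In~\S\ref{s:petal} we prove our form of bounded parabolic multiplicity: in a chart, the displacement of $g$ cannot decay much faster than $e^{-Aqy}$ with the depth $y$. In~\S\ref{s:charts} we build a chart from a sublevel set of $|g'-1|$ and show that the displacement is at least $Q^{-C}$ near its boundary. These two facts give Theorem~\ref{thm:A}. In~\S\ref{s:dim} we show that if $\dim\mu>0$, then all sufficiently close returns are flat. Lemma~\ref{lem:B} and Theorem~\ref{thm:C} are proved in~\S\ref{s:tower}, with the help of an arithmetic lemma from the Appendix.

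\subsection{Discussion}
For a Brjuno number that is not Herman, (B) and Theorem~\ref{thm:arnold} describe the two ends of the range $0<a<1$. We expect that in the Arnold family a single value of $a$ separates analytic conjugacy from dimension zero, but we do not prove this. We also do not treat Blaschke products, because we fill holes using the maximum principle for entire functions.

\section{Preparation: bands and their coordinates}\label{s:prep}

This section lets us pass between two measures of the distance from $g$ to the identity: the function $g'-1$ in the plane, and the displacement in the coordinate of a band.

From now on $f\in\FN$. Except in~\S\ref{s:dim}, the letters $c,C$ denote positive constants that depend only on $N$ and may change from line to line. For the classical tools (Koebe's theorems, the two-constants theorem, Beurling's projection theorem) see~\cite{Ahl73}.

The set $P=\bigcup_{0\le j<q}f^j(S)$ consists of at most $Nq$ cosets of $\Z$. Any local inverse of $g$ extends univalently over any simply connected domain that avoids $P$. If $|g'-1|<t$ on $\R$, let $\Omega_t$ be the component of $\{|g'-1|<t\}$ containing $\R$. It is simply connected by the maximum principle, and it is not $\C$ because $g$ is not affine. So $\Omega_t$ is a band. If $g$ is $\delta$-flat and $t\ge\delta$, then
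\begin{equation}\label{eq:flat}
|g(x)-x|\le\delta\dist(x,\partial\Omega_t),\qquad x\in\R .
\end{equation}

\subsection{Distortion}
Let $\Phi\colon\Sigma_h\to U$ uniformize a band, and let $w$ have depth $y$. Koebe's theorems and the Schwarz lemma give
\begin{equation}\label{eq:K1}
\Big|\frac{\Phi''(w)}{\Phi'(w)}\Big|\le\frac4y,\qquad
\frac y4|\Phi'(w)|\le\dist(\Phi(w),\partial U)\le2y|\Phi'(w)|,\qquad
|\Phi'(w)|\le\frac2{\min\{y,1/2\}}.
\end{equation}
The last bound holds because the image of $D(w,\min\{y,1/2\})$ is disjoint from its translate by $1$. Since $\Phi'=1$ somewhere in each real period, integrating the first bound gives
\begin{equation}\label{eq:K2}
|\log\Phi'|\le\frac2h\ \text{ on }\R,\qquad
\Big(\frac yh\Big)^4\le\Big|\frac{\Phi'(w')}{\Phi'(w)}\Big|\le\Big(\frac hy\Big)^4\ \text{ for }w'\in[\Re w,w].
\end{equation}
If $f$ is injective on $U$, then $f\circ\Phi$ also uniformizes a band, so $\|f\|\le4/h$. In an $\eps$-chart, $|F'-1|\le1/2$ on $\Sigma_{h-3\eps}$, so $F$ is injective there. Hence
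\begin{equation}\label{eq:hbound}
h\le4/\|f\|\le 4N\ \text{ if $f|_U$ is injective},\qquad h\le4/\|f\|+3\eps\ \text{ if $U$ is an $\eps$-chart}.
\end{equation}

\begin{lem}\label{lem:schwarz}
Let $\psi\colon\Sigma_h\to\Sigma_{h+s}$, $s\ge0$, be holomorphic and real on $\R$, with $\psi(w+1)=\psi(w)+1$. If $w\in\Sigma_h$ has depth at least $y$, where $0<y\le1/2$, then
\[
|\psi'(w)-1|\le Cs/y^2,\qquad|\psi(w)-w-\psi(0)|\le C(1+h)s/y^2 .
\]
\end{lem}
\begin{proof}
The periodic harmonic function $u=\Im(\psi-\id)$ vanishes on $\R$ and has mean zero on each horizontal line. By the maximum principle, $u\le s$ on the upper half of $\Sigma_h$. So the mean of $|u|$ is at most $2s$ on horizontal lines in the upper half, and by symmetry on all of them. Therefore $|\nabla u(w)|\le Cy^{-3}\iint_{D(w,y)}|u|\le Cs/y^2$. The second bound follows by integration.
\end{proof}

\subsection{Derivative versus displacement}

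\begin{lem}\label{lem:dict}
Let $\Phi\colon\Sigma_h\to U$ uniformize a band.
\begin{enumerate}[label=\upshape(\alph*)]
\item Let $0<y\le s$ and $s+y\le h$. Suppose that $g\circ\Phi=\Phi\circ(\id+v)$ and $|v|\le\sigma y$ on $\Sigma_{s+y}$, with $\sigma\le c$. Then $|g'-1|\le C\sigma$ on $\Phi(\Sigma_s)$, and $g$ is $C\sigma$-flat.
\item Let $0<y\le h$. Suppose that $|g'\circ\Phi-1|\le\sigma$ at all points of depth $\ge y$, and that $|g(x)-x|\le\sigma\dist(x,\partial U)$ on $\R$. If $\rho:=13\sigma h^5/y^4\le y$, then $g\circ\Phi=\Phi\circ(\id+v)$ with $|v|\le\rho$ at all points of depth $\ge y$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) For $w\in\Sigma_s$ we have $|v'(w)|\le\sigma$ and
\[
g'(\Phi(w))=(1+v'(w))\,\Phi'(w+v(w))/\Phi'(w).
\]
So~\eqref{eq:K1} gives the first claim. If $x=\Phi(w)$ is real, then $|g(x)-x|\le2\sigma y\Phi'(w)$, while $\Phi(\Sigma_s)\supset D(x,y\Phi'(w)/4)$. This gives the second.

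(b) Integrate $g'-1$ along the $\Phi$-image of $[\Re w,w]$. By~\eqref{eq:K1} and~\eqref{eq:K2},
\[
|g(\Phi(w))-\Phi(w)|\le3\sigma h(h/y)^4|\Phi'(w)|<\tfrac14\rho\,|\Phi'(w)| .
\]
Thus $g(\Phi(w))\in\Phi(D(w,\rho))$ by the one-quarter theorem.
\end{proof}

\section{Petals}\label{s:petal}

If the displacement of $g$ decays very fast with the depth, then somewhere $g$ looks like a parabolic map with many petals in an interval of length $o(1/q)$. As in Fatou's classical argument, every petal has to attract its own singular orbit. To locate the petals we use a rescaling of Wiman--Valiron and Zalcman type.

Consider an $\eps$-chart of height $h$, and assume that $|\theta-p/q|\le\eps\le1/(4q^2)$. Then
\begin{equation}\label{eq:iter}
|F^j(w)-w-jp/q|\le2q\eps\le\frac1{2q}\qquad\text{for }w\in\Sigma_{h-q\eps},\ 0\le j\le q .
\end{equation}
Put
\[
v=F^q-\id-p,\qquad M(y)=\max\{|v(w)|:|\Im w|\le h-y\},\quad q\eps<y\le h .
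\]
We have $g\circ\Phi=\Phi\circ(\id+v)$ and $0<M\le2q\eps$. By periodicity and symmetry, the maximum is attained on the line $\Im w=h-y$. So $\log M$ is convex and non-increasing.

\begin{petal}\label{lem:petal}
There is $A=A(N)\ge1$ such that
\[
M(y)\ \ge\ \min\{1,qy'\}^A\,e^{-Aq(y-y')}\,M(y')\qquad\text{whenever }8q\eps\le y'\le y\le h .
\]
\end{petal}
\begin{proof}
Let $m(y)$ be minus the left derivative of $\log M$. It is non-increasing and upper semicontinuous. It suffices to show that $m(y)\le A\max\{q,1/y\}$ on $[8q\eps,h]$. If this fails, there is a sequence of maps, fractions, charts, and depths $y_1\in[8q\eps,h]$ along which
\[
m(y_1)/q\to\infty,\qquad y_1m(y_1)\to\infty .
\]
All limits below are taken along this sequence.

\smallskip\noindent\textbf{Step 1: rescaling.}
Let $y_*$ maximize $(y-y_1/2)m(y)$ on $[y_1/2,y_1]$. Denote the maximum by $\Lambda$, and put $\nu=m(y_*)\ge m(y_1)$. Then $\Lambda\to\infty$, and
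\[
\nu\le m(y)\le\frac{\nu}{1-2/\sqrt\Lambda}\qquad\text{on }[y_*-2\sqrt\Lambda/\nu,\ y_*].
\]
Let $y_0$ be the midpoint of this interval. Choose $w_0$ with $\Im w_0=h-y_0$ and $|v(w_0)|=M(y_0)$. The functions $e^\zeta v(w_0-i\zeta/\nu)/v(w_0)$ equal $1$ at $\zeta=0$ and are bounded by $1+o(1)$ on compact subsets of $\C$. Hence they converge to $1$.

Write $i\nu v(w_0)=\tau e^{i\chi}$ with $\tau>0$ and $0\le\chi<2\pi$. Since $m\ge\nu$ on $[y_1/4,y_1/2]$,
\[
\tau=\nu M(y_0)\le2q\eps\,\nu e^{-\nu y_1/4}\le\tfrac14\nu y_1e^{-\nu y_1/4}\to0 .
\]
Put $W(\zeta)=w_0-i(\zeta+i\chi)/\nu$ and $\Xi=\Phi\circ W$. Then, locally uniformly in $\C$,
\[
g\circ\Xi=\Xi\circ T,\qquad T(\zeta)=\zeta+\tau(e^{-\zeta}+o(1)),\qquad\Xi'/\Xi'(0)\to1 .
\]
The last limit holds because $\Xi$ is univalent on disks about $0$ whose radii tend to infinity.

For $0\le l\le N$, let $L_l(Z)=\log Z+2\pi il$ on the right half-plane. In the coordinate $Z$ the map $T$ reads $Z\mapsto Z+\tau+o(\tau)$. So, with $k=\lfloor2/\tau\rfloor$,
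\begin{equation}\label{eq:flow}
T^j(L_l(Z))-L_l(Z+j\tau)\to0,
\end{equation}
uniformly for $0\le j\le k$ and locally uniformly in $Z$. Our petals are the topological disks $\Delta_l=\Xi(L_l(D(2,1)))$.

\smallskip\noindent\textbf{Step 2: eventually each $\Delta_l$ meets $\bigcup_{j<qk}f^j(S)$.}
By~\eqref{eq:flow} and Rouch\'e's theorem, on $D(5/2,1/4)$ there are holomorphic maps $\xi$ with $T^k\circ\xi=L_l$ and $\xi(Z)\to L_l(Z-2)$. Thus $\Xi\circ\xi$ is a local inverse of $g^k$ composed with $\Xi\circ L_l$, and
\[
(\Xi\circ\xi)'(Z)/\Xi'(0)\to1/(Z-2)\qquad\text{on }D(5/2,1/4).
\]
If the claim fails along a subsequence, then $\Xi\circ\xi$ extends univalently to $D(2,1)$. By the theorems of Koebe and Vitali, the function $1/(Z-2)$ then extends holomorphically to $D(2,1)$, which is absurd.

\smallskip\noindent\textbf{Step 3: counting.}
There are $N+1$ petals and at most $N$ cosets in $S$. So there are $l\ne l'$, points $\zeta\in L_l(D(2,1))$ and $\zeta'\in L_{l'}(D(2,1))$, and $0\le j<qk$, such that $f^j(\Xi(\zeta))-\Xi(\zeta')\in\Z$. Write $j=j'q+j''$ with $0\le j''<q$, and put $\zeta_1=T^{j'}(\zeta)$. Then
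\[
F^{j''}(W(\zeta_1))-W(\zeta')\in\Z .
\]
By~\eqref{eq:flow}, $\zeta_1$ stays bounded and $|\Im\zeta_1-2\pi l|<\pi$. In particular, $W(\zeta_1)-W(\zeta')=O(1/\nu)=o(1/q)$. Now~\eqref{eq:iter} shows that $j''p/q$ is at distance less than $1/q$ from $\Z$, so $j''=0$. It follows that $\zeta_1=\zeta'$, which contradicts $l\ne l'$.
\end{proof}

\section{Seed, Symmetrization and Non-degeneracy Lemmas}\label{s:charts}

In this section we prove Theorem~\ref{thm:A}. The Seed Lemma shows that $\Omega_t$ is not too thin. The Symmetrization Lemma turns it into a chart with almost no loss of height. The Non-degeneracy Lemma gives the lower bound on $M$ that the Petal Lemma then propagates inward.

\subsection{An initial band}

\begin{seed}\label{lem:seed}
There is an absolute $\omega_0>0$ such that, if $|g'-1|\le\delta$ on $\R$ and $C\delta^{\omega_0}<t\le1/2$, then $\hgt\Omega_t\ge c/q^2$.
\end{seed}
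\begin{proof}
Let $x\in\R$ and $s>0$, and suppose that the annulus $\{3s<|z-g(x)|<5s\}$ avoids $P$. The real inverse of $g$ near $g(x)+4s$ extends to a univalent map $\psi$ on the part of the annulus where $-\pi/4<\arg(z-g(x))<3\pi/2$. On the segment of argument $0$ we have $|\psi'-1|\le2\delta$. By Koebe's theorem and the two-constants theorem,
\[
|\psi'-1|\le C\delta^{\omega_0}\quad\text{on the arc}\quad\{g(x)+4se^{i\phi}:0\le\phi\le5\pi/4\}.
\]
Therefore $\psi(g(x)+4se^{i\phi})$ stays within $s$ of $x+4se^{i\phi}$. This curve, together with $\R$, separates the upper half of $D(x,2s)$ from infinity, and $|g'-1|<t$ on both. By the maximum principle and symmetry, $D(x,2s)\subset\Omega_t$.

Let $r=r(x)=\dist(x,\partial\Omega_t)$. We have shown that the annulus meets $P$ for every $s\ge r$. Taking $s=r$ and $s=4r$, we get $z_1,z_2\in P$ such that
\[
|g(x)-z_1|<5r,\qquad 7r<|z_1-z_2|<25r .
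\]
The points $x$ that correspond to a given pair lie in an interval of length $4|z_1-z_2|$, and there $1/r(x)\le25/|z_1-z_2|$. Up to integer translation, $P$ has at most $Cq^2$ pairs with $|z_1-z_2|\le25$. Hence $\int_0^1dx/r(x)\le1+Cq^2$. On the other hand, the hyperbolic length of $[0,1]$ in $\Omega_t$ equals $\pi/(2\hgt\Omega_t)$, and it is at most $2\int_0^1dx/r(x)$.
\end{proof}

\subsection{From a band to a chart}

\begin{symm}\label{lem:symm}
Let $g$ be $t$-flat, and let $\Psi\colon\Sigma_H\to\Omega_t$ be a uniformization. Suppose that $\eps\le\min\{H/8,1/3\}$ and $t\le c\eps^{10}$. Then $|\theta-p/q|\le\eps$, and there is an $\eps$-chart containing $\Psi(\Sigma_{H-4\eps})$.
\end{symm}
\begin{proof}
By~\eqref{eq:flat}, Lemma~\ref{lem:dict}(b) applies to $\Omega_t$ with $\sigma=t$. With $y=H/2$ and Cauchy's estimate, it shows that $g$, and hence $f$, is injective on $\Psi(\Sigma_{H/4})$. So $H\le16N$ by~\eqref{eq:hbound}. With $y=\eps$, it gives
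\[
g\circ\Psi=\Psi\circ(\id+\tilde v),\qquad|\tilde v|\le\tau:=Ct\eps^{-4}\quad\text{on }\Sigma_{H-\eps}.
\]
In particular, $|q\theta-p|\le\tau\le\eps$. Moreover $g$, and hence each $f^j$ with $j\le q$, is injective on $\Psi(\Sigma_{H-2\eps})$. Applying the last bound of~\eqref{eq:K1} to $f^j\circ\Psi$, we get $f^j(\Psi(\Sigma_{H-3\eps}))\subset\Sigma_{32N/\eps}$.

For $H-4\eps\le s\le H-3\eps$, let $V_s$ be the domain $\bigcup_{j<q}f^j(\Psi(\Sigma_s))$ together with the interiors of all Jordan curves in it. The $V_s$ form an increasing family of bands of height at most $32N/\eps$. Since $f^q(\Psi(\Sigma_s))\subset\Psi(\Sigma_{s+\tau})$, the maximum principle gives $f(V_s)\subset V_{s+\tau}$. By the pigeonhole principle, there is an $s$ with
\[
\hgt V_{s+\tau}-\hgt V_s\le C\tau\eps^{-2}\le\eps/8 .
\]
Let $\iota$ and $\psi$ represent the inclusion $V_s\to V_{s+\tau}$ and the map $f\colon V_s\to V_{s+\tau}$ in uniformizing coordinates, chosen so that $\iota(0)=0$. By Lemma~\ref{lem:schwarz}, at depths $\ge\eps/4$ the maps $\iota$ and $\psi$ are within $Ct\eps^{-9}\le\eps/8$ of $\id$ and $\id+\psi(0)$, respectively. By Rouch\'e's theorem, $F=\psi\circ\iota^{-1}$ is defined at all depths $>\eps$ in the coordinate of $V_{s+\tau}$, and it is within $\eps/4$ of $\id+\psi(0)$ there. It represents $f$, so its rotation number on $\R$ is $\theta$. Hence $|\theta-\psi(0)|\le\eps/4$, and $V_{s+\tau}$ is an $\eps$-chart.
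\end{proof}

\subsection{Displacement near the boundary}\label{ss:nondeg}
We now fix the scales:
\[
\lambda=Q^{-\bk},\qquad\eta=\lambda^4,\qquad\eps=\lambda^5,\qquad t=\lambda^{51}.
\]
Here $\bk=\bk(N)$ is large. Since $Q\ge2$, this makes $\lambda$ smaller than any prescribed $c/q^C$. Let $g$ be $\delta$-flat, where $\delta$ is at most a sufficiently high power of $1/Q$, depending on $\bk$.

By Lemma~\ref{lem:seed}, $H=\hgt\Omega_t\ge c/q^2$. Let $\Phi\colon\Sigma_h\to U$ uniformize the $\eps$-chart given by Lemma~\ref{lem:symm}. Then
\begin{equation}\label{eq:U}
H-4\eps\le h,\qquad c/q^2\le h\le4N+1,\qquad|g(x)-x|\le16\delta\dist(x,\partial U)\ \text{ on }\R ,
\end{equation}
with $c$ independent of $\bk$. The last bound follows from~\eqref{eq:flat} and~\eqref{eq:K1}, because $U\supset\Psi(\Sigma_{H/2})$. This chart satisfies the assumptions of~\S\ref{s:petal}, and $8q\eps\le\eta$.

\begin{nondeg}\label{lem:nondeg}
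If $\bk$ is large enough, then $M(\eta)\ge\lambda^{300}$.
\end{nondeg}
\begin{proof}
The constants in this proof do not depend on $\bk$. Suppose that $M(\eta)<\lambda^{300}$. By Lemma~\ref{lem:dict}(a),
\begin{equation}\label{eq:small}
|g'-1|\le C\lambda^{296}\qquad\text{on }U'=\Phi(\Sigma_{h-2\eta}).
\end{equation}
So $U'\subset\Omega_t$, and by~\eqref{eq:U} the heights of these two bands differ by at most $3\eta$. Let $w\in\Sigma_h$ have depth $\lambda$, and put $z=\Phi(w)$ and $r=\lambda|\Phi'(w)|$. Apply Lemma~\ref{lem:schwarz} to $\psi=\Psi^{-1}\circ\Phi$ on $\Sigma_{h-2\eta}$, with $y=\lambda/2$. The errors are $O(\lambda^2)$, so $|\psi'(w)|\ge1/2$ and $\psi(w)$ has depth at most $2\lambda$ in $\Sigma_H$. By~\eqref{eq:K1},
\begin{equation}\label{eq:near}
\dist(z,\partial\Omega_t)\le8r .
\end{equation}

We claim that $D(g(z),400r)$ meets $P$. Otherwise, the inverse branch of $g$ sending $g(z)$ to $z$ is univalent on this disk, and its image contains $D(z,80r)$. Then $|g'|\le10$ on $D(z,40r)$, while~\eqref{eq:small} holds on $D(z,r/8)$. Since $\log4/\log320>1/5$, the three-circles theorem gives $|g'-1|\le C\lambda^{59}<t$ on $D(z,10r)$. This contradicts~\eqref{eq:near} and proves the claim. As $|g(z)-z|\le r$, we get $\dist(z,P)\le401r$.

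Now take the points $w_j=j\lambda+i(h-\lambda)$, $0\le j<\lfloor1/\lambda\rfloor$, with the corresponding $z_j$ and $r_j$. The disks $D(z_j,r_j/8)\subset\Phi(D(w_j,\lambda/2))$ are pairwise disjoint modulo $\Z$. Comparing areas, we see that one coset in $P$ can serve at most $C$ indices $j$ with $r_j$ in a given dyadic range. By~\eqref{eq:K1} and~\eqref{eq:K2},
\[
\lambda e^{-2/h}(\lambda/h)^4\le r_j\le2 ,
\]
so at most $C(q^2+\log\frac1\lambda)$ dyadic ranges occur. Hence $1/\lambda\le Cq\,(q^2+\log\frac1\lambda)$. This is false for large $\bk$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Fix $\bk$, and take the chart of~\S\ref{ss:nondeg}. Lemmas~\ref{lem:petal} and~\ref{lem:nondeg} give a constant $C_1=C_1(N)$ such that
\begin{equation}\label{eq:lower}
M(y)\ge Q^{-C_1}e^{-Aqy},\qquad\eta\le y\le h .
\end{equation}
Lemma~\ref{lem:dict}(b) with $y=h$, together with~\eqref{eq:U}, gives $M(h)\le C\delta$. If the exponent in the hypothesis $\delta\le Q^{-C}$ is large, it follows that
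\[
h\ge\frac1{2Aq}\log\frac1\delta .
\]

For the second assertion we use the following consequence of Beurling's projection theorem and the two-constants theorem. There is an absolute $\omega\in(0,1)$ such that, if $|G|\le1$ on $D(w,2\rho)$ and $|G|\le\delta$ on a path from $\overline{D(w,\rho)}$ to $\partial D(w,2\rho)$, then $|G(w)|\le\delta^\omega$; here $G$ is holomorphic.

Put $y=\frac\omega{4Aq}\log\frac1\delta$. We may assume that $4/q\le y\le h/2$. It suffices to show that $K\subset\Phi(\Sigma_{h-y})$. If this fails, there is a path $\gamma\subset\overline{\Sigma_{h-y}}$ from $\R$ to the line $\Im w=h-y$ with $\Phi(\gamma)\subset K$. The function $G=g'\circ\Phi-1$ satisfies $|G|\le\delta$ on the paths $F^j(\gamma)$, $0\le j<q$, and on their integer translates. By Lemma~\ref{lem:dict}(a), $|G|\le1$ on $\Sigma_{h-2/q}$.

Let $\Im w=h-y-3/q$. By~\eqref{eq:iter}, one of these paths passes within $1/q$ of $w$. Its endpoint has depth at most $y+1/(2q)$, so it leaves $D(w,2/q)$. Hence $|G(w)|\le\delta^\omega$. By symmetry and the maximum principle, the same bound holds at all depths $\ge y+3/q$. Now~\eqref{eq:lower} and Lemma~\ref{lem:dict}(b) give
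\[
Q^{-C_1}e^{-3A}\delta^{\omega/4}\le M(y+3/q)\le Cq^4\delta^\omega .
\]
This is impossible when $\delta$ is less than a sufficiently high power of $1/Q$.\qed

\section{Measures of positive dimension}\label{s:dim}

The mean displacement of $f^{q_n}-p_n$ with respect to $\mu$ is $\beta_n$. If $\dim\mu>0$, the displacement is therefore small at many well-separated points. We interpolate at these points twice. The first interpolation is crude but produces a chart. In that chart the Petal Lemma is available, and boundedly many points suffice. In this section constants may depend on $f$.

\begin{lem}\label{lem:interp}
Let $X$ be a compact subset of a bounded simply connected domain $V$. There are $\rho<1$ and $C$, depending only on $(X,V)$, with the following property. If $u$ is holomorphic on $V$, and $|u|\le\delta$ at $k$ points of $X$ at mutual distances $\ge\sigma$, where $\sigma\le1$, then
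\[
\sup_X|u|\le\rho^k\sup_V|u|+\delta\,(C/\sigma)^k .
\]
\end{lem}
\begin{proof}
The Lagrange polynomial $L$ of $u$ at these points satisfies $|L|\le\delta k(\operatorname{diam}V/\sigma)^{k-1}$ on $V$. The function $u-L$ has $k$ zeros in $X$. By the Schwarz lemma, $\sup_X|u-L|\le\rho^k\sup_V|u-L|$, where $\rho$ is the pseudo-hyperbolic diameter of $X$ in $V$.
\end{proof}

\begin{prop}\label{prop:dim}
Suppose that $\dim\mu>0$. There is $C_f$ such that, if $n$ is large and $\log q_{n+1}\ge C_f\log^2Q_n$, then $g=f^{q_n}-p_n$ is $q_{n+1}^{-1/2}$-flat.
\end{prop}
\begin{proof}
Write $q=q_n$, $Q=Q_n$ and $\beta=\beta_n<1/q_{n+1}$. By hypothesis, $\beta$ is less than any fixed power of $1/Q$ once $n$ is large.

\smallskip\noindent\textbf{Step 1: separated points.}
The set where the lower pointwise dimension of $\mu$ vanishes has Hausdorff dimension zero, so it does not have full measure. Hence there are $\kappa>0$ and a set $E$ with $\mu(E)\ge\kappa$ such that $\mu[x-r,x+r]\le r^\kappa/\kappa$ for all $x\in E$ and $r\le1$.

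Since $g-\id$ has constant sign on $\R$, we have $\int|g-\id|\,d\mu=\beta$. So the set $E'=\{x\in E:|g(x)-x|\le2\beta/\kappa\}$ has measure at least $\kappa/2$. Choose an interval $I$ with $\mu(I)=2/q$ and $\mu(E'\cap I)\ge\kappa/(2q)$. A maximal $\sigma$-separated subset of $E'\cap I$ has at least $\kappa^2/(2q\sigma^\kappa)$ points. Thus, for a suitable $\sigma=Q^{-C}$,
\begin{equation}\label{eq:points}
I\text{ contains $q$ points at mutual distances $\ge\sigma$ at which }|g-\id|\le C\beta .
\end{equation}
In particular, $|I|\ge\sigma\ge\beta$.

\smallskip\noindent\textbf{Step 2: polynomial flatness.}
We use the complex form of Denjoy's distortion estimate, as in~\cite{Yoc02}. The intervals $f^j(I)$, $0\le j<q$, cover the circle with multiplicity at most $3$. So the maps $f^j$, $j\le q$, have bounded distortion on $I$, and $\sum_{j<q}(f^j)'(x)\le C/|I|$ for $x\in I$. It follows that for a small $c_0>0$,
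\begin{equation}\label{eq:denjoy}
\Big|\log\frac{(f^j)'(z)}{(f^j)'(x)}\Big|\le\frac12\qquad\text{for }x\in I,\quad|z-x|<c_0|I|,\quad0\le j\le q .
\end{equation}
Indeed, if this holds for all indices less than $j$, then $\sum_{i<j}|f^i(z)-f^i(x)|\le Cc_0$, and $\log f'$ is Lipschitz near $\R$. In particular, the $f^j$ are univalent on these disks.

Let $V$ be the $c_0|I|$-neighborhood of $I$, and let $X$ be its closed $\frac12c_0|I|$-neighborhood. By Denjoy's inequality $g'\le C$ on $\R$, so~\eqref{eq:denjoy} and~\eqref{eq:points} give $|g-\id|\le C|I|$ on $V$. Rescale $I$ to unit length, and apply Lemma~\ref{lem:interp} to $k\le q$ of the points~\eqref{eq:points}. We obtain
\[
|g-\id|\le\delta_1|I|\ \text{ on }X,\qquad\delta_1=C\rho^k+\beta\,(C/\sigma)^{k+1}.
\]
Take $k=\lceil C'\log Q\rceil$ with $C'$ large, and then take $C_f$ large. This makes $\delta_1$ less than any prescribed power of $1/Q$.

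Modulo $\Z$, every real point has the form $f^j(x)$ with $x\in I$ and $j<q$. Put $r=c_0|I|(f^j)'(x)/16$. Each point of $D(f^j(x),r)$ is $f^j(z)$ for some $z\in D(x,c_0|I|/4)$, and by~\eqref{eq:denjoy},
\[
|g(f^j(z))-f^j(z)|=|f^j(g(z))-f^j(z)|\le C\delta_1r .
\]
By Cauchy's estimate, $g$ is $C\delta_1$-flat. So we may assume that Theorem~\ref{thm:A} gives an $\eps_n$-chart $\Phi$ of height $h\ge11/q$.

\smallskip\noindent\textbf{Step 3: interpolation in the chart.}
We use the notation of~\S\ref{s:petal}. By~\eqref{eq:iter}, the first $q$ iterates under $F$ of any real interval $J$ of length $2/q$ cover the circle. This has two consequences. First, $\mu(\Phi(J))\ge1/q$, so $\Phi^{-1}(I)$ has length at most $4/q$. Second, $\sup_\R|v|\le2\sup_J|v|$. This is because $v(F^j(w))=F^j(w+v(w))-F^j(w)$, and $(F^j)'\le2$ on $\R$ by~\eqref{eq:iter} and Cauchy's estimate.

Let $w_0$ be the midpoint of $\Phi^{-1}(I)$. Put $X'=\overline{D(w_0,2/q)}$ and $V'=D(w_0,10/q)$. By Lemma~\ref{lem:petal},
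\begin{equation}\label{eq:doubling}
\sup_{V'}|v|\le M(h-10/q)\le e^{10A}M(h)\le2e^{10A}\sup_{X'}|v| .
\end{equation}
By~\eqref{eq:K1}, $\Phi$ has bounded distortion on $[w_0-3/q,w_0+3/q]$, so $cq\sigma\le\Phi'\le2q$ there. Hence the preimages of the points~\eqref{eq:points} are $\sigma/(2q)$-separated points of $X'$, and $|v|\le C\beta/\sigma$ at them. Rescale by $q$, and apply Lemma~\ref{lem:interp} to $(X',V')$ and a fixed number $k_0$ of these points, chosen so that $2e^{10A}\rho^{k_0}\le1/2$. By~\eqref{eq:doubling}, the first term on the right is absorbed by the left side, and $\sup_{X'}|v|\le\beta Q^C$. Using~\eqref{eq:doubling} again, we get $|v|\le\beta Q^C$ on $\Sigma_{10/q}$.

By Lemma~\ref{lem:dict}(a), $g$ is $\beta Q^C$-flat, and $\beta Q^C\le q_{n+1}^{-1/2}$ for large $n$.
\end{proof}

\section{The tower of heights and the Herman condition}\label{s:tower}

We now add up the gains of Theorem~\ref{thm:A} over all levels. Constants without the subscript $f$ again depend only on $N$. Since $q_{k+2}\ge2q_k$,
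\begin{equation}\label{eq:tails}
\sum_{k\ge n}\frac{\log^jQ_k}{q_k}\le C\,\frac{\log^jQ_n}{q_n},\qquad j=1,2 .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:B}}
An $\eps_{n+1}$-chart is an $\eps_n$-chart. Together with~\eqref{eq:hbound}, this gives~\eqref{eq:B0}.

To prove~\eqref{eq:B1}, let $\Phi$ uniformize an $\eps_{n+1}$-chart of height $h$. Write $q=q_n$, $Q=Q_n$, $g=f^q-p_n$ and $Y=q_{n+1}h$. It suffices to show that
\[
D_n\ge h+(c\log Y-C\log Q)/q .
\]
Since $D_n\ge h$, we may assume that $Y$ exceeds a large fixed power of $Q$. Put $y=\min\{h/4,1/q\}$. As $h\le4N+1$, we have $q_{n+1}y\ge cY/q$, which is large. Since $q\eps_{n+1}\le1/q_{n+1}$, condition~\eqref{eq:chart} gives
\[
|F^q-\id-p_n|\le2/q_{n+1}\ \text{ on }\Sigma_{h-y},\qquad F^j(\Sigma_{h-3y})\subset\Sigma_{h-2y}\ \text{ for }j<q .
\]
By Lemma~\ref{lem:dict}(a), $g$ is $\delta$-flat and $|g'-1|\le\delta$ on $\Phi(\Sigma_{h-2y})$, where $\delta=Cq/Y$. Theorem~\ref{thm:A} with $K=\Phi(\Sigma_{h-3y})$ gives
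\[
D_n\ge h-\frac3q+\frac cq\log\frac Y{Cq},
\]
as required. Note that, by~\eqref{eq:B0}, estimate~\eqref{eq:B1} remains true when $c$ is decreased.

Now let $\dim\mu>0$ and let $k$ be large. We claim that
\begin{equation}\label{eq:step}
D_k\ge D_{k+1}+\frac{c\log q_{k+1}-C_f\log^2Q_k}{q_k}.
\end{equation}
By~\eqref{eq:B0}, we may assume that Proposition~\ref{prop:dim} applies on level $k$. If $D_{k+1}\ge1/q_k$, then~\eqref{eq:step} follows from~\eqref{eq:B1}. If $D_{k+1}<1/q_k$, it follows from the bound $D_k\ge c\log q_{k+1}/(2q_k)$, which is given by Proposition~\ref{prop:dim} and Theorem~\ref{thm:A}. Summing~\eqref{eq:step} over $k\ge n$ and using~\eqref{eq:tails}, we obtain~\eqref{eq:B2}.\qed

\subsection{Proof of Theorem~\ref{thm:C}}
By~\eqref{eq:B0} and~\eqref{eq:B2}, $\theta$ is Brjuno. Suppose that it is not Herman. Let $(x_n)$ be the sequence given by Lemma~\ref{lem:arith}; it depends only on $\theta$. Put $u_n=\beta_{n-1}x_n$. Since $\ell_k\le\log q_{k+1}$ for $k\ge2$, that lemma gives, for large $n$,
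\begin{equation}\label{eq:u}
\frac{x_n}{2q_n}\le u_n\le\sum_{k\ge n}\frac{\log q_{k+1}}{q_k},\qquad
u_n\le u_{n+1}+\frac{\log x_{n+1}}{q_n},\qquad
\frac{x_n}{\log^2Q_n}\to\infty .
\end{equation}
Let $c\le1$ and $C$ be the constants of Lemma~\ref{lem:B}. Put $\gamma=c/2$, $C'=C+\gamma\log_2(4/\gamma)$, and
\[
d_n=\gamma u_n-C'\sum_{k\ge n}\frac{\log Q_k}{q_k}.
\]
By~\eqref{eq:tails}, there is $m=m(\theta,N)$ such that for all $n\ge m$ the inequalities~\eqref{eq:u} hold and
\[
q_nd_n\ge\gamma x_n/4\ge1 .
\]

We claim that $D_n\ge d_n$ for all $n\ge m$. For $n$ large, depending on $f$, this follows from~\eqref{eq:B2} and~\eqref{eq:u}. If $n\ge m$ and $D_{n+1}\ge d_{n+1}$, then~\eqref{eq:B1} and~\eqref{eq:u} give
\[
D_n\ge d_{n+1}+\frac{\gamma\log(\gamma x_{n+1}/4)-C\log Q_n}{q_n}
\ge d_{n+1}+\frac{\gamma\log x_{n+1}-C'\log Q_n}{q_n}\ge d_n .
\]
This proves the claim by downward induction. In particular, $D_m\ge1/q_m$. Since $3\eps_m\le1/(2q_m)$, estimate~\eqref{eq:B0} yields $\|f\|\le8q_m$.\qed

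\appendix
\section{Brjuno numbers that are not Herman}

For such a number, some orbit of the maps $r_n$ stays below $\bB_n$ forever. This orbit may be much smaller than $\log q_n$, so our error terms could destroy it. We replace it by a larger sequence.

\begin{lem}\label{lem:arith}
Let $\theta$ be Brjuno but not Herman. There is a sequence $x_n\ge1$, defined for all large $n$, such that
\[
x_n<\bB_n,\qquad x_n\le\alpha_nx_{n+1}+\log x_{n+1},\qquad x_n/\log^2q_n\to\infty .
\]
\end{lem}
\begin{proof}
Call a non-negative sequence $(x_n)_{n\ge m}$ \emph{admissible} if $x_{n+1}\ge r_n(x_n)$ for all $n\ge m$. Then $x_{n+1}\ge1$, and the second inequality of the lemma holds. Indeed, if $x_n\le\ell_n$, then $x_n\le\log x_{n+1}$. If $x_n>\ell_n$, then $x_n\le\alpha_nx_{n+1}+\ell_n$ and $x_{n+1}\ge e^{\ell_n}$. We need two more properties.

\smallskip
(1) \emph{If $(x_n)$ is admissible, then so is $(e^{x_n})$.} We must check that $r_n(e^x)\le e^{r_n(x)}$ for $x\ge0$. Write $\ell=\ell_n$. For $x\le\ell$, this follows from $r_n\le\exp$. For $x>\ell$, it follows from
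\[
r_n(x)\ge x-\ell+e^\ell\ge x+\ell+(1-\ell)^+,\qquad r_n(e^x)\le e^{x+\ell}\big(1+(1-\ell)^+\big).
\]

(2) \emph{If $(x_n)$ is admissible and $x_k\ge\bB_k$, then $x_n\ge\beta_{k-1}/\beta_{n-1}$ for all $n>k$.} We have $\bB_n=\ell_n+\alpha_n\bB_{n+1}$. So $x_n\ge\bB_n$ implies $x_{n+1}-\bB_{n+1}\ge(x_n-\bB_n+1)/\alpha_n$, and the claim follows by induction.

\smallskip
Since $\theta$ is not Herman, some admissible sequence satisfies $x_n<\bB_n$ for all $n\ge m$. Apply the exponential to it repeatedly. The first term eventually exceeds $\bB_m$, so there is an admissible $(x_n)$ that stays below $(\bB_n)$ while $(e^{x_n})$ does not. By (1) and (2), there is $c>0$ with
\begin{equation}\label{eq:exp}
e^{x_n}\ge c\,q_n\qquad\text{for large }n .
\end{equation}

It remains to prove the growth condition. Put $L_n=\log(1/\beta_{n-1})=\log q_n+O(1)$, so that $L_{n+1}=L_n+\ell_n$. For $j\in\{1,2\}$, put $s_n=x_n/L_n^j$. If $x\ge\ell_n$, then $r_n(x)\ge e^{\ell_n/2}x$, because $e^{\ell/2}\ge\max\{1,\ell\}$ for $\ell\ge0$. If $L_n\ge8$, then $(L_{n+1}/L_n)^j\le e^{\ell_n/4}$. Hence, for large $n$,
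\[
s_{n+1}\ge\min\big\{e^{\ell_n/4}s_n,\ e^{x_n}/L_{n+1}^j\big\}.
\]
As $\sum\ell_n=\infty$, we conclude that $s_n\to\infty$ provided that $e^{x_n}/L_{n+1}^j\to\infty$. The Brjuno condition gives $L_{n+1}=o(q_n)$, so for $j=1$ this proviso follows from~\eqref{eq:exp}. Thus $x_n/L_n\to\infty$. In particular $e^{x_n}\ge q_n^2$ for large $n$, which gives the proviso for $j=2$.
\end{proof}

\end{document}
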